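# Modeling limits: monadic dependence, mass transport and Borel removal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hereditary class of graphs has modeling limits if and only if it is monadically dependent. The existence half holds for structures in any countable signature. We also show that classes of bounded expansion have modeling limits satisfying the strong finitary mass transport principle, while some nowhere dense class does not. This disproves a conjecture of Nešetřil and Ossona de Mendez. Finally, we disprove the Borel removal conjecture of Lovász and Szegedy.

## 1. Introduction

Let $A$ be a finite structure with a probability measure, uniform unless stated otherwise. The *Stone pairing* $\langle\varphi,A\rangle$ is the probability that a first-order formula $\varphi$ holds at independent random elements. A sequence $(A_n)$ is *FO-convergent* if all its Stone pairings converge.

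A *modeling* is a structure on a standard Borel probability space $(V,\nu)$ in which every definable relation is Borel. It is a *modeling limit* of $(A_n)$ if its Stone pairings, including those of sentences, are the limits of those of $A_n$. A class *has modeling limits* if every FO-convergent sequence in it has one.

Nešetřil and Ossona de Mendez [16] describe the connected components of a limit while having, in general, no limit structure to work with. We answer three basic questions about when such a structure exists and how well it can behave.

**Existence.** A monotone class of graphs has modeling limits exactly when it is nowhere dense. This was announced in [18], and a gap in the existence proof was repaired by Braunfeld, Nešetřil and Ossona de Mendez [6]. They proved the strongest previous result: monadically stable classes have modeling limits.

A class is *monadically dependent* if every expansion by unary predicates of every model of its common theory is NIP. For graph classes this is equivalent to not transducing the class of all graphs [2, 5].

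**Theorem 1.**

(a) *Every FO-convergent sequence from a monadically dependent class of finite structures in a countable signature has a modeling limit. The finite structures may carry arbitrary probability measures.*

(b) *A hereditary class of graphs has modeling limits if and only if it is monadically dependent.*

Part (a) covers many unstable classes, including all classes of bounded clique-width or bounded twin-width.

**Mass transport.** A graph modeling is *strong* if it satisfies the strong finitary mass transport principle: if $A,B$ are Borel, every vertex of $A$ has at least $a$ neighbours in $B$, and every vertex of $B$ has at most $b$ neighbours in $A$, then $a\nu(A)\le b\nu(B)$.

Conjecture 6.1 of [18] asserts that nowhere dense classes have strong modeling limits. This was known for trees [17], bounded path-width [9] and bounded tree-width [11].

**Theorem 2.**

(a) *Every FO-convergent sequence from a class of bounded expansion has a strong modeling limit.*

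(b) *Some FO-convergent sequence from a nowhere dense class has no strong modeling limit.*

Part (a) includes planar graphs and all proper minor-closed classes.

**Borel removal.** Lovász and Szegedy conjectured that every measurable graph on $[0,1]$ has the same subgraph densities as a Borel graph in which every finite induced subgraph has positive induced density; see [6, Conjecture 1]. This holds with "Lebesgue" in place of "Borel" [19], and it holds for monadically stable graphs [6].

**Theorem 3.** *There is a Borel graph $L$ on $[0,1]$ such that every Borel graph with the same subgraph densities as $L$ has a finite induced subgraph of induced density zero.*

Sections 2–6 can be read independently.

## 2. Proof of Theorem 1(a)

Fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. Let $\mathbb A$ be the ultraproduct of the given sequence $(A_i)$, and let $\mathfrak M\succ\mathbb A$ be sufficiently saturated. Its theory is monadically NIP. We use the following dichotomy of Shelah [20], as stated in [4, Theorem 1.1 and Definition 3.1].

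**Fact 2.1.** *Let $M\prec\mathfrak M$ and $M\subseteq C$. If $\operatorname{tp}(d/C)$ is finitely satisfiable in $M$ and $c$ is a single element, then $\operatorname{tp}(dc/C)$ or $\operatorname{tp}(d/Cc)$ is finitely satisfiable in $M$.*

As in [6], the modeling will be a union of countable pieces over a countable model. We replace forking independence by iterated limits of sequences. The main point is that finitely many sequences of witnesses suffice for all parameters at once.

### 2.1. No grids

The configuration below is a form of the pre-coding configurations of [4, 5].

**Lemma 2.2.** *Let $\varphi(z,y,w)$ be a formula with $z$ a single variable, and put*
$$\theta(y,y',w,w')=\exists z\,\bigl(\varphi(z,y,w)\wedge\neg\varphi(z,y',w)\wedge\neg\varphi(z,y,w')\bigr).$$
*There is $K$ for which no tuples $b_1,\dots,b_K,d_1,\dots,d_K$ satisfy $\theta(b_n,b_{n'},d_\alpha,d_{\alpha'})$ for all $n<n'$ and $\alpha<\alpha'$.*

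*Proof.* Otherwise compactness gives infinite such sequences in a small model $M$. Let $p,q$ be their global limit types along $\mathcal U$. Let $C\supseteq M$ realize all types of finite tuples over $M$. Choose successively
$$b'\models p|C,\qquad b\models p|Cb',\qquad d'\models q|Cbb',\qquad d\models q|Cbb'd'.$$
Then $\theta(b,b',d,d')$ holds; let $c$ be a witness. The type $\operatorname{tp}(dd'/Cbb')$ is finitely satisfiable in $M$, so Fact 2.1 applies.

If $\operatorname{tp}(dd'c/Cbb')$ is finitely satisfiable in $M$, then $\varphi(z,b,w)\wedge\neg\varphi(z,b',w)$ has a solution in $M$. This contradicts $b\equiv_M b'$.

If $\operatorname{tp}(dd'/Cbb'c)$ is finitely satisfiable in $M$, choose $c_0b_0\equiv_M cb$ in $C$. Finite satisfiability gives $\varphi(c_0,b_0,d)\wedge\neg\varphi(c_0,b_0,d')$. This contradicts $d\equiv_C d'$. ∎

### 2.2. Closed arrays

Let $M\prec\mathfrak M$ be countable. A sequence of finite tuples $(b_n)$ from $M$ is *convergent* if every formula with parameters in $\mathfrak M$ is eventually constant on it. It is *eventually indiscernible* (cf. [10]) if every parameter-free formula has a constant value on $(b_{n_1},\dots,b_{n_k})$ for all $n_1<\dots<n_k$ with $n_1$ large.

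Eventual indiscernibility is a Borel condition, and by Ramsey's theorem every sequence has such a subsequence. It implies convergence. Indeed, otherwise compactness gives an indiscernible sequence on which a formula alternates infinitely often, contradicting NIP [21].

Call an array $(a_{j,n})\in M^{\omega\times\omega}$ *closed* if every sequence $(b_n)$ formed by finitely many of its rows is convergent and has the following property. For each formula $\varphi(z,y,w)$ there is a finite set $J$ of rows such that, for every tuple $d$ in $\mathfrak M$:

> $(*)$ If $\varphi(z,b_n,d)$ has a solution in $M$ for infinitely many $n$, then either some $c\in M$ satisfies $\varphi(c,b_n,d)$ for all large $n$, or some $j\in J$ satisfies $\varphi(a_{j,n},b_n,d)$ for all large $n$.

**Lemma 2.3.** *There is a universally measurable map assigning to each $s\in M^\omega$ a closed array whose row $0$ is a subsequence of $s$.*

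*Proof.* We maintain an infinite set $I\subseteq\omega$ and finitely many rows indexed by $I$ that are jointly eventually indiscernible. Start with a subsequence of $s$.

To treat a given $\varphi$ and $(b_n)$, start with $J=\emptyset$ and repeat the following step. If $(*)$ fails at some $d$, shrink $I$ to the indices at which a solution in $M$ exists. Add a row of such solutions, put it in $J$, and shrink $I$ again to restore eventual indiscernibility.

Suppose the step is performed $K$ times, with parameters $d_\alpha$ and new rows $(c^\alpha_n)$. By convergence and the failures of $(*)$:

- $\varphi(c_n^\alpha,b_n,d_\alpha)$ holds for all $n\in I$;
- for each $n$, $\varphi(c_n^\alpha,b_{n'},d_\alpha)$ fails for all large $n'\in I$;
- for $\alpha<\alpha'$, $\varphi(c_n^\alpha,b_n,d_{\alpha'})$ fails for all large $n\in I$.

Choosing $K$ large and rapidly increasing indices contradicts Lemma 2.2. So $(*)$ holds after fewer than $K$ steps. We pad with copies of row $0$, so that the number of new rows does not depend on $s$.

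Property $(*)$ survives passing to subsequences and changing finitely many terms. Treat all pairs $(\varphi,(b_n))$ in turn, including those involving new rows. Finally diagonalize, taking the $t$-th element of the $t$-th index set. Each row then has finitely many undefined entries, which we fill with a fixed element of $M$.

It remains to check measurability. A step depends on $d$ only through $\operatorname{tp}(d/M)$, a point of a Polish space. Since $M$ is countable, the relation "this type, new index set and new row form a legal step from this state" is Borel. By the Jankov–von Neumann theorem [13, 18.1], both the decision to take a step and the choices made can be taken universally measurable. The same holds for the initial subsequence. Compositions of universally measurable maps are universally measurable. ∎

### 2.3. The model

Let $(a^t)_{t\in[0,1]}$ be a Borel family of closed arrays, and write $a^t_n$ for the $n$-th column. There are tuples $e^t=(e^t_j)_{j\in\omega}$ in $\mathfrak M$ such that, for all $t_1<\dots<t_k$ and all formulas $\varphi$ over $M$, the truth values satisfy
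$$\varphi(e^{t_1},\dots,e^{t_k})=\lim_{n_k}\cdots\lim_{n_1}\varphi(a^{t_1}_{n_1},\dots,a^{t_k}_{n_k}).\tag{1}$$
For finitely many $t$, realize the limit types successively in increasing order. Compactness gives the general case.

**Lemma 2.4.** *The set $N=M\cup\{e^t_j:t\in[0,1],\,j\in\omega\}$ is an elementary submodel of $\mathfrak M$. It has a standard Borel structure in which all definable relations and the map $t\mapsto e_0^t$ are Borel.*

*Proof.* We apply the Tarski–Vaught test. Suppose $\exists z\,\varphi(z,\bar e^1,\dots,\bar e^k)$ holds, where $\varphi$ is over $M$, $\bar e^i$ is a finite subtuple of $e^{t_i}$, and $t_1<\dots<t_k$. Let $b^i_n$ be the corresponding subtuple of $a^{t_i}_n$.

Let $W_i$ be the following statement: for $\mathcal U$-most $n_k$, …, for $\mathcal U$-most $n_{i+1}$, the formula
$$\varphi(z,\bar e^1,\dots,\bar e^i,b^{i+1}_{n_{i+1}},\dots,b^k_{n_k})\tag{2}$$
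has a solution in $M$. Then $W_0$ holds by (1), because $M\prec\mathfrak M$.

Assume $W_{i-1}$. Apply $(*)$ to $(b^i_n)$, with all other parameters collected in $d$. For most $n_k,\dots,n_{i+1}$, formula (2) then has a solution in $M$ or a solution $e^{t_i}_j$ with $j\in J$. The finite set $J$ does not depend on these indices. Hence either $W_i$ holds, or a single $e^{t_i}_j$ works for most indices. In the latter case it satisfies $\varphi(z,\bar e^1,\dots,\bar e^k)$ by (1). If that case never occurs, $W_k$ gives a witness in $M$. Thus $N\prec\mathfrak M$.

By (1), every definable relation pulls back to a Borel relation on $M\sqcup([0,1]\times\omega)$. Also by (1), an equality $e^t_j=e^{t'}_{j'}$ with $t\neq t'$ forces this element to lie in $M$. So we obtain a Borel transversal by taking $M$ together with the pairs $(t,j)$ for which $e^t_j\notin M\cup\{e^t_i:i<j\}$. Identify $N$ with this transversal. ∎

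### 2.4. The measure

For a formula with parameters in $\mathbb A$, let $\langle\varphi\rangle$ be the ultralimit of its Stone pairings.

**Lemma 2.5.** *There are a countable $M\prec\mathbb A$ and $M$-definable maps $m_n$, each with finite range contained in $M$, such that every formula $\varphi(x,\bar y)$ over $M$ satisfies*
$$\sum_n\bigl\langle\varphi(x,\bar y)\not\leftrightarrow\varphi(m_n(x),\bar y)\bigr\rangle<\infty.$$

*Proof.* The sets $\varphi(a,\cdot)\,\triangle\,\varphi(a',\cdot)$ form a family of bounded VC-dimension in $\mathcal U$-most $A_i$. By the $\varepsilon$-net theorem [12], some set of tuples, of size bounded independently of $i$, meets every member of measure greater than $2^{-n}$. The ultraproduct of these nets is finite.

Choose a countable $M\prec\mathbb A$ containing such a net for every $n$ and every formula over $M$. Enumerate the formulas $\varphi(x,\bar y)$ over $M$. Partition the elements $x$ according to the values of the first $n$ formulas on their $2^{-n}$-nets. This partition is finite and $M$-definable. Let $m_n$ select a representative in $M$ from each part. For each fixed $\varphi$, the $n$-th summand is eventually at most $2^{-n}$. ∎

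The numbers $\langle\varphi\rangle$ define a probability measure on the type space $S_k(M)$. Let $(x_1,\dots,x_k)$ realize a random type. The sequences $s_i=(m_n(x_i))_n$ are independent and have a common law $\lambda$.

By Borel–Cantelli, the following holds almost surely for every formula over $M$ and every $i$: replacing $x_i$ by $m_n(x_i)$ eventually leaves its value unchanged. Since all $m_n(x_i)$ lie in $M$, we may iterate and obtain
$$\varphi(x_1,\dots,x_k)=\lim_{n_k}\cdots\lim_{n_1}\varphi\bigl(m_{n_1}(x_1),\dots,m_{n_k}(x_k)\bigr).\tag{3}$$
The same holds for every order of the limits. All inner limits exist, so passing to subsequences changes nothing.

Choose a Borel map $t\mapsto s^t$ sending Lebesgue measure to $\lambda$. Apply Lemma 2.3 and modify the result on a null set to obtain a Borel family of closed arrays $a^t$. Give the model $N$ of Lemma 2.4 the law of $e^t_0$. By (1) and (3), $\langle\varphi,N\rangle=\langle\varphi\rangle$ for every $\varphi$. This proves Theorem 1(a). ∎

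## 3. Proof of Theorem 1(b)

Only necessity remains. For a formula $\psi(x,y)$, let $d_\psi(x,x')$ be the measure of $\psi(x,\cdot)\,\triangle\,\psi(x',\cdot)$.

**Lemma 3.1.** *Let $\delta>0$ and $S_n\subseteq V(G_n)$ with $|S_n|\ge\delta|G_n|$. Suppose $d_\psi\ge\delta$ on all but $o(|G_n|^2)$ pairs from $S_n$. Then no subsequence of $(G_n)$ has a modeling limit.*

*Proof.* Take independent random vertices $x_0,\dots,x_K$. As in [16], the mixed moments of $(d_\psi(x_0,x_i))_{1\le i\le K}$ are Stone pairings. So this vector converges in law to its counterpart in any modeling limit.

The closed event $\min_i d_\psi(x_0,x_i)\ge\delta$ has probability at least $\delta-o(1)$ in $G_n$, hence at least $\delta$ in the limit. But in a modeling, $x\mapsto\psi(x,\cdot)$ takes values in the separable space $L^1(\nu)$. This probability therefore tends to $0$ as $K\to\infty$, a contradiction. ∎

We recall the patterns of Dreier, Mählmann and Toruńczyk [7]. An *$r$-crossing* has roots $a_i,b_j$ and disjoint $r$-vertex paths $\pi_{ij}$, with indices in an interval of integers. There are three kinds.

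- In a *star* crossing, the start of $\pi_{ij}$ is joined to $a_i$ and its end to $b_j$.
- A *clique* crossing is a star crossing with each root's neighbourhood made into a clique.
- In a *half-graph* crossing, the start of $\pi_{ij}$ is joined to all $a_{i'}$ with $i'\le i$, and its end to all $b_{j'}$ with $j'\le j$.

The $r+2$ *layers* are the two sets of roots and the $r$ sets of vertices at a given position on the paths. A *flip* complements adjacency between some pairs of layers and inside some layers. A *comparability grid* is the comparability graph of the product order on pairs $(i,j)$.

By [7], a hereditary class that is not monadically dependent contains all comparability grids, or contains arbitrarily large flipped $r$-crossings of one kind for some fixed $r\ge1$.

Let $n\ge2$ be a power of two. Let $h$ be an $n\times n$ zero-one Hadamard matrix, so distinct rows differ in $n/2$ places. Put
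$$X=[1,n]\times[n+1,2n],\qquad Y=[n+1,2n]\times[1,n],$$
$$R=X\cup Y\cup\{(i,j):h_{ij}=1\}\cup\{(i,0),(0,i):1\le i\le n\}.$$
In the grid case, let $H_n$ be the subgraph induced on $R$. Otherwise, let it be the unflipped subgraph induced on the roots indexed by $[0,2n]$ and the paths indexed by $R$.

For $(i,j)\in X$ and $(i',j')\in Y$, let $x$ be the start of $\pi_{ij}$ and $y$ the end of $\pi_{i'j'}$. In the grid case use the cells themselves. We find a formula, independent of $n$, such that
$$H_n\models\psi(x,y)\iff h_{ij'}=1.\tag{4}$$

*Star and clique crossings.* Use $\operatorname{dist}(x,y)\le r+3$ and $\operatorname{dist}(x,y)\le r+1$, respectively. If $\pi_{ij'}$ is present, it gives a path of this length. The path $\pi_{i'j}$ is always absent. So if $\pi_{ij'}$ is absent too, every $x$–$y$ path traverses at least two further paths $\pi$. Its length is then at least $2r+4$ or $2r+1$, respectively.

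*Grid.* Say that some common neighbour of $x,y$ is adjacent to all the others. The common neighbours are the cells of $R$ that are at most $(i,j')$. They include the incomparable cells $(i,0)$ and $(0,j')$, and $(0,0)\notin R$. So the only candidate is $(i,j')$, and it works if present.

*Half-graph crossing, $r=1$.* Inclusion of neighbourhoods defines the product order on the path vertices, and relates none of them to a root. Use the grid formula.

*Half-graph crossing, $r\ge2$.* Strict inclusion of neighbourhoods occurs only between roots on the same side. Delete each edge $uv$ for which some neighbour $v'$ of $u$ has $N(v')\subsetneq N(v)$. This definably produces the star case.

To handle flips we use twins as markers, following [7]. Add $r+3$ *markers* from each layer that are isolated in the unflipped graph. For the root layers, use indices above $2n$. For the other layers, use one vertex from each of $r(r+3)$ distinct paths $\pi_{tt}$ with $t<0$. The resulting flipped graph $G_n$ belongs to the class. In the grid case put $G_n=H_n$.

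Call two vertices *twins* if they have the same adjacency to all other vertices. Each marker has at least $r+2$ twins. A non-marker has no marker twin, since $H_n$ has no isolated vertex. No two vertices of $H_n$ in the same layer are twins, so a non-marker has at most $r+1$ twins. Thus the markers are definable.

For a non-marker $u$, take any marker $z$ with the same adjacency as $u$ to all other markers. Their layers are flipped alike. Hence $uv$ is an edge of $H_n$ exactly when $u$ and $z$ differ in their adjacency to $v$ in $G_n$. So (4) is expressible in $G_n$ by a fixed formula.

Finally, $|G_n|=O(n^2)$. There are $n^2$ vertices $x$, and two of them in different rows are distinguished by at least $n^2/2$ vertices $y$. Pass to an FO-convergent subsequence and apply Lemma 3.1. ∎

## 4. Proof of Theorem 2(a)

We use transitive fraternal augmentations [15] and a form of the quantifier elimination of [8].

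Classes of bounded expansion have orientations of bounded out-degree. Bounded expansion is preserved by adding an apex, by lexicographic product with $K_2$, and by taking depth-one minors [15].

Suppose $f$ maps each vertex to itself or to a neighbour. Adding the edges $\{f(u),v\}$ for all edges $uv$ then preserves bounded expansion. To see this, contract the stars $\{(v,0)\}\cup\{(u,1):f(u)=v\}$ in the product with $K_2$. In particular, for two such functions we may add all edges $\{y,f(g(y))\}$ and $\{f(y),g(y)\}$.

Expand the given graphs $G_n$ by countably many unary functions, so that the set $F$ of unary terms has the following properties for every $n$.

1. There are $f_1,\dots,f_D$ such that distinct $u,v$ are adjacent exactly when some $f_i$ maps one to the other.
2. For $f,g\in F$ there is a finite $H\subseteq F$ such that, for every $y$, some $h\in H$ maps one of $f(y),g(y)$ to the other.
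3. For every quantifier-free $\theta(y)$, all $t,u_1,\dots,u_l\in F$ and every $s$, there are $g_1,\dots,g_s\in F$ as follows. For every $z$, some of the $g_i(z)$ form a family of solutions of $\theta(y)\wedge t(y)=z$ with pairwise disjoint sets $\{u_1(y),\dots,u_l(y)\}$. This family has size $s$ or is maximal.
4. For $f\in F$ and $k\ge1$, a constant function $c_{f,k}$ names the vertex with the $k$-th largest $f$-preimage, provided $k\le|G_n|$.

Meet these requirements one at a time, keeping the graphs of all functions used so far inside a class of bounded expansion. For 1 and 2, orient the relevant graphs with bounded out-degree. For 3, use $g_i(z)=z$ as the default value; no edges beyond those of $t$ are needed. Each instance of 4 adds an apex.

Pass to a subsequence that is FO-convergent in this functional language. Let $T$ be its limit theory and $\mu$ its limit measure on $S_1(T)$. Write $[y]$ for the substructure generated by $y$.

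**Lemma 4.1.** *$T$ eliminates quantifiers, and every substructure of a model of $T$ is elementary.*

*Proof.* We show that if a quantifier-free formula $\psi(y,\bar x)$ has a solution, then it has one in the substructure $B$ generated by $\bar x$. By compactness, finitely many terms then suffice as witnesses. This gives quantifier elimination, and the Tarski–Vaught test gives the second assertion.

Let $y\notin B$ be a solution. List the terms applied to $y$ in $\psi$, together with the identity and a constant function. By 2, among those with values in $B$ there is a term $t$ such that all their values have the form $h(t(y))$. Let $u_1,\dots,u_l$ be the listed terms with values outside $B$. Let $\theta$ record these equations and the equality pattern of the listed terms at $y$.

Let $Z$ be the finite set of values of the terms in $\bar x$ occurring in $\psi$. Apply 3 with $z=t(y)$ and $s=|Z|+1$. The resulting family lies in $B$. It is not maximal, since $y$ could be added. So it has $s$ members, and for one of them all the values $u_i$ avoid $Z$. That member satisfies $\psi$. ∎

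Call an element *constant* if it is generated by the values of the constant functions. Let $V$ consist of the pairs $(p,\ell)$, where $p=\operatorname{tp}(y)\in S_1(T)$ and $\ell$ labels the non-constant elements of $[y]$ injectively by numbers in $[0,1]$. We code $V$ as a Borel subset of $S_1(T)\times[0,1]^F$. Define
$$f(p,\ell)=\bigl(\operatorname{tp}(f(y)),\ \ell|_{[f(y)]}\bigr).$$
These functions are Borel, and $(p,\ell)$ generates a copy of $[y]$.

We claim that $V\models T$. By Lemma 4.1, $T$ is universally axiomatizable, so it suffices to check finite unions of one-generated substructures. Suppose substructures $B,C\subseteq V$ are models of $T$. Their intersection contains the constants and is elementary in both. So they amalgamate disjointly over it inside a model of $T$. As the language consists of unary functions, $B\cup C$ is a substructure of that model. The claim follows by induction.

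By quantifier elimination, all definable relations of $V$ are Borel. Define $\nu$ by choosing $p$ according to $\mu$ and the labels independently and uniformly.

For independent $x,x'\in V$, almost surely $f(x)=g(x')$ occurs only at constant elements. The same is true in the limit of $(G_n)$, because
$$\Pr\bigl[f(x)=g(x')\notin\{c_{f,1},\dots,c_{f,k}\}\bigr]\le1/k.$$
In both cases, the type of a random tuple is therefore the same function of its independent $\mu$-distributed 1-types. So $V$ is a modeling limit.

It remains to prove that $V$ is strong. First observe that for $f,g\in F$,
$$f\text{ is injective and measure preserving on }\{x:g(f(x))=x\}.\tag{5}$$
Indeed, in each $G_n$ it is a bijection onto $\{y:f(g(y))=y\}$, so it transports the distribution of types correctly. Since $[f(x)]=[x]$, it also preserves the distribution of labels.

The set $V_\infty$ of vertices of infinite degree is null, because the average degrees are bounded. If $x\notin V_\infty$, all its neighbours lie in the elementary submodel $[x]$. Thus the edges of $V\setminus V_\infty$ are covered by countably many maps as in (5). In that induced graph we therefore have
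$$\int_A\deg_B\,d\nu=\int_B\deg_A\,d\nu\tag{6}$$
for all Borel sets $A,B$.

Now let $A,B,a,b$ be as in the mass transport principle. For $f\in F$, let $A_f$ be the set of $x\in A$ for which $f(x)$ is a neighbour of $x$ in $B\cap V_\infty$. Then $f$ is at most $b$-to-one on $A_f$.

The part of $A_f$ where $x\in[f(x)]$ is null by (5). On the remaining part, changing the label of $x$ itself leaves $f(x)$ unchanged. With the type and all other labels fixed, at most $b$ values of this label give a point of $A_f$. So this part is null by Fubini's theorem.

Hence almost every vertex of $A$ has no neighbour in $B\cap V_\infty$, and (6) gives $a\nu(A)\le b\nu(B)$. ∎

## 5. Proof of Theorem 2(b)

We build graphs $G_k$, $k\ge6$, whose vertices are *hubs*, *links* and *spacers*. The links and spacers induce a path whose ends are links. Each link is adjacent to two hubs, and there are no further edges. Each hub has degree at least five. The *hub graph* $H_k$ has the hubs as vertices and the links as edges.

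Start with $H_6=K_{5,5}$ and no spacers. Suppose $G_k$ has $s$ hubs. Choose a large family of injective $s$-tuples from a set $[N]$, and place a copy of $G_k$ on each tuple, with its own links and spacers. Discard unused elements of $[N]$. We require:

(i) the incidence graph of the family has girth greater than $2k$;

(ii) every map from the hubs to a triangle-free graph on at most $k$ vertices sends at most $3/4$ of the links to edges.

To obtain such a family, choose $CN$ independent uniform tuples. For a fixed map in (ii), a random pair goes to an edge with probability at most $2/3$, since three points never go to a triangle. By Hoeffding's inequality, the fraction of links going to edges exceeds $0.7$ with probability at most $e^{-CN/450}$. For large $C$, a union bound covers all maps and target graphs, of which there are at most $k^N2^{k^2}$. The expected number of non-injective tuples and of incidence cycles of length at most $2k$ is bounded as $N\to\infty$. Deleting $o(N)$ tuples gives (i) and (ii).

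Join the paths of the copies into one path, inserting $k$ new spacers between consecutive copies. The result is $G_{k+1}$.

Every cycle of length at most $k$ in $G_{k+1}$ lies in one copy of $G_k$, by (i) and the length of the new connecting paths. In particular, all hub graphs are triangle-free.

Consider a subdivision of $K_t$, $t\ge3$, with at most $r$ inner vertices per edge. If it lies in $G_{k+1}$ and $k\ge3(r+1)$, each of its subdivided triangles lies in one copy. The copies are edge-disjoint, so the whole subdivision lies in one copy. By descent, $t$ is bounded in terms of $r$. Thus the class is nowhere dense.

If $G_k$ has $m_k$ links, then $m_{k+1}\ge2m_k$, and the ratio of spacers to links increases by at most $k/m_k$ at this step. There are fewer hubs than links. So the proportion of links is bounded away from zero.

Suppose an FO-convergent subsequence has a strong modeling limit, with domain a Borel subset of $[0,1]$. Hubs are defined by having degree at least five, so links and spacers are also definable. The set $\Lambda$ of links has positive measure.

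The non-hubs induce a Borel graph of maximum degree two. By [14], it has a finite Borel colouring in which distinct vertices at distance at most two get different colours. The edges between two colour classes form a matching, which preserves measure by the mass transport principle. Hence the connectivity relation of this graph is measure preserving.

By Lusin's theorem, there is a compact $K\subseteq\Lambda$ with $\nu(K)>\frac34\nu(\Lambda)$ on which the two hubs of a link vary continuously. The corresponding edges form a compact graph on $[0,1]$ without loops or triangles. By compactness, its quotient by a sufficiently fine partition into intervals also has no loops or triangles. Take $k\ge6$ at least the number of intervals.

In $G_n$ with $n>k$, cutting the path at all runs of more than $k$ spacers partitions the links into the edge sets of copies of $H_{k+1}$. This is a definable equivalence relation with classes of fixed finite size, so the same description holds in the limit. By (ii), each class has at most $3/4$ of its links in $K$. The relation is measure preserving, so $\nu(K)\le\frac34\nu(\Lambda)$, a contradiction. ∎

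## 6. Proof of Theorem 3

Adjacency in $L$ will be decided by a sequence of tests that almost surely stops. We then study a null family of tuples on which no test ever fails. A Borel correction of $L$ must put an edge in almost every such tuple, and a symmetry argument shows that it cannot.

### 6.1. Keys and words

The following gadget is inspired by the coding construction of Alon, Moitra and Sudakov [1].

At *level* $k\ge1$ put $n=16k$. Fix a code $\gamma:\{0,1\}^k\to\{0,1\}^n$ with all pairwise distances in $[n/4,3n/4]$. A random code has this property with positive probability.

Let $Q=\{0,1\}^8$. A *word* is an element of $Q^n$. A *key* is a tuple $\sigma=(\sigma_j(0),\sigma_j(1))_{j\le n}\in(Q^2)^n$, so it has $256k$ bits. For a *block* $i\in\{0,1\}^k$ and a *sign* $s\in\{0,1\}$, put
$$\operatorname{enc}_\sigma(i,s)=\bigl(\sigma_j(\gamma(i)_j\oplus s)\bigr)_{j\le n}.$$
Two words *clash* if they agree in at least $n/4$ positions. The following facts are immediate.

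- **(K1)** For fixed $i$ and uniform $\sigma$, the words $\operatorname{enc}_\sigma(i,0)$ and $\operatorname{enc}_\sigma(i,1)$ are independent and uniform.
- **(K2)** The words $\operatorname{enc}_\sigma(i,s)$ and $\operatorname{enc}_\sigma(i',s')$ clash unless $i=i'$ and $s\ne s'$.
- **(K3)** Independent uniform words clash with probability at most $2^n|Q|^{-n/4}=2^{-16k}$.

Call $\sigma$ *good* if $\operatorname{enc}_\sigma$ is injective. If it is not good, (K2) shows that $\operatorname{enc}_\sigma(i,0)$ and $\operatorname{enc}_\sigma(i,1)$ clash for some $i$. So a uniform key is good with probability at least $1-2^{-15k}$.

A word *decodes under* $\sigma$ if $\sigma$ is good and the word lies in the image of $\operatorname{enc}_\sigma$. It then determines a block and a sign.

### 6.2. The graph

Fix a finite tournament $P$ in which any five vertices have a common out-neighbour; a large random tournament works. Put $r=2000|P|^2$.

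The *variables of level $k$* are a level-$k$ key $\sigma_k(u,v,b)$ for each arc $u\to v$ and each $b\in[r]$, and a sign $s_k(u)$ for each $u\in P$. These variables are *owned by* $u$. We regard them as collections of bits.

A *type* is a triple $(p,A,\varepsilon)$, where $p\in P$ is its *sort*, $A\subseteq[r]$ has size three, and $\varepsilon\in\{0,1\}$. Let $D_k(p,A)$ consist of the bits of
$$s_{k+1}(u)\quad\text{and}\quad\sigma_{k+1}(u,v,b)\qquad(u\to p,\ u\to v,\ b\in A).$$
There are at most $rk$ such bits. Fix a placement of them in $r$ blocks of length $k$. Unused positions are set to zero when encoding and ignored when decoding.

A *point* of sort $p$ is a sequence of records, one for each level. Its level-$k$ record consists of keys $\kappa_k(v,b)$ for $p\to v$ and words $w_k(u,b)$ for $u\to p$, where $b\in[r]$.

Let $N$ exceed the square of the number of types. For each type take $N$ copies of the space of points of its sort, each with the uniform product measure. Call these copies *parts*, and let $J$ be the number of parts.

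Let $x$ have sort $p$ and let $y$ have type $(q,A,\varepsilon)$, with $p\to q$. The *process* $(x,y)$ runs in rounds and stops at the first failed test. Round $1$ consists of test (R). Round $k\ge2$ consists of (O), (R), (C), in that order.

- **(O)** Use the values of the level-$k$ variables given by the message of round $k-1$. For every $b\in A$, check that $\kappa_k^x(v,b)=\sigma_k(p,v,b)$ whenever $p\to v$. Also check that $w_k^x(u,b)$ decodes under $\sigma_k(u,p,b)$ with sign $s_k(p)$ whenever $u\to p$ and $u\to q$.
- **(R)** For every $b\in[r]$, check that $w_k^y(p,b)$ decodes under $\kappa_k^x(q,b)$. The decoded assignment to $D_k(q,A)$ is the *message* of round $k$. The sign decoded for $b=1$ is the *sign* of round $k$.
- **(C)** Check that the level-$(k+1)$ bits decoded from $x$ in (O) agree with the new message wherever both are defined.

Join $x$ to $y$ if the process stops at (O) or (C) in some round $k$ and the sign of round $k-1$ equals $\varepsilon$. For independent uniform points the process almost surely stops, because the probability of passing (R) tends to zero.

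Join points $y,y'$ of the same type in different parts if, for some $k$, their records agree below level $k$ and no corresponding words clash at any level $l\ge k$. There are no other edges between points.

A *cylinder* is the set of points of one part with finitely many initial records prescribed. For each cylinder add a *gadget*: the $(J+1)$-st power of a cycle. Choose the cycle lengths distinct and greater than $10J$. Join one vertex of the gadget to every point of its cylinder.

Give every part and every gadget vertex positive mass, with total mass one. This defines a Borel graph $L$. Pulling it back along a measure-preserving Borel map gives a graph on $[0,1]$ with the same densities, so it suffices to work with $L$.

### 6.3. Two constraints

**Lemma 6.1.** *Let $y,y'$ be adjacent points of the same type. Suppose the processes $(x,y)$ and $(x,y')$ pass rounds $1,\dots,k$, with the same message and opposite signs in round $k$. Then $x$ is not adjacent to both $y$ and $y'$.*

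*Proof.* The records of $y,y'$ differ at level $k$, so their corresponding words do not clash at any later level.

In round $k+1$, test (O) has the same outcome in both processes. If it fails, only one of the two signs equals $\varepsilon$, and we are done. If (R) fails in either process, that pair is non-adjacent. Otherwise (K2) gives the same new message and opposite new signs. Test (C) then has the same outcome in both processes, and a failure again gives only one edge.

Continue by induction. If neither process stops, neither edge is present. ∎

A *transversal* consists of one point of each type. It is *$k$-coherent* if:

- all its processes pass rounds $1,\dots,k$;
- their round-$k$ messages are restrictions of a single assignment;
- the round-$k$ sign of $(x,y)$ depends only on the sort of $y$.

**Lemma 6.2.** *A $1$-coherent transversal with no edges between different sorts is $k$-coherent for every $k$.*

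*Proof.* Suppose it is $k$-coherent, with assignment $\xi$ to the variables of level $k+1$. Call $y$ *active* if its $\varepsilon$ is the round-$k$ sign of its sort. As there are no edges, a process $(x,y)$ with $y$ active cannot stop at (O) or (C) in round $k+1$.

Let $x$ have sort $p$ and let $b\in[r]$. Choose $q$ with $p\to q$ and an active $y$ of sort $q$ with $b\in A_y$. Test (O) shows that the keys $\kappa^x_{k+1}(v,b)$ agree with $\xi$. Given $u\to p$, we may also require $u\to q$. Then $w^x_{k+1}(u,b)$ decodes under the key prescribed by $\xi$, with the sign prescribed by $\xi$.

It follows that all processes pass (O) and (R) in round $k+1$, and that the new signs depend only on the sort. Let $\mu(x,u)$ be the assignment decoded from the words $w^x_{k+1}(u,\cdot)$. It remains to show that all these assignments agree, which also implies that every test (C) passes.

Suppose $\mu(x,u)$ and $\mu(x',u')$ both assign a bit $\theta$, owned by $o$. Let $p,p'$ be the sorts of $x,x'$. Choose a common out-neighbour $q$ of $u,p,u',p',o$. Choose an active $y$ of sort $q$ such that $A_y$ contains:

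- the indices of the blocks holding $\theta$ in $x$ and in $x'$;
- the index $b$ of the key containing $\theta$, if $\theta$ is a key bit.

Test (C) for $(x,y)$ and $(x',y)$ gives
$$\mu(x,u)(\theta)=\mu(y,p)(\theta),\qquad \mu(x',u')(\theta)=\mu(y,p')(\theta).$$
Next choose a common out-neighbour $q'$ of $p,p',q,o$. Choose an active $z$ of sort $q'$ such that $A_z$ contains the index of the block holding $\theta$ in $y$, and its key index if any. Test (C) for $(y,z)$ shows that both right-hand sides equal $\mu(z,q)(\theta)$. ∎

### 6.4. Transfer from a Borel correction

Suppose $B$ is a Borel graph with the same densities as $L$, all of whose finite induced subgraphs have positive density. By the uniqueness theorem for graph limits [3], $B$ and $L$ have measure-preserving pullbacks that agree almost everywhere. Disintegrating gives a Borel map $\Phi:V(L)\times[0,1]\to V(B)$ such that
$$\Phi(x,\zeta)\sim\Phi(x',\zeta')\iff x\sim x'\tag{7}$$
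for almost all pairs $(x,\zeta),(x',\zeta')$.

Choose an independent uniform $\zeta$ for each part and each gadget vertex. Write $\hat x=\Phi(x,\zeta)$, using the appropriate $\zeta$. Almost surely (7) holds between all gadget vertices, and we assume this from now on.

Call a point $x$ *faithful* if (7) holds between $x$ and every gadget vertex. A uniform point chosen independently of the $\zeta$'s is almost surely faithful.

**Lemma 6.3.** *Let $x_1,\dots,x_l$ be faithful points in distinct parts, and let $k\ge1$. There are points $x_i'$ in the same parts, with the same first $k$ records, such that $x_i'\sim x_j'$ exactly when $\hat x_i\sim\hat x_j$, and every process among them stops.*

*Proof.* Let $C_i$ be the cylinder given by the first $k$ records of $x_i$, and let $\Delta_i$ be its gadget. The subgraph of $B$ induced on the $\hat x_i$ and the $\hat v$, $v\in\bigcup_i\Delta_i$, has positive density in $L$. So it has a map $h$ to $L$ preserving adjacency and non-adjacency, such that all processes among the images stop.

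The map $v\mapsto h(\hat v)$ is injective on $\Delta_i$, because its vertices have distinct neighbourhoods. Each image lies in a clique of size $J+2$, whereas a clique containing a point has size at most $J+1$. So the image consists of gadget vertices. It is connected and regular of the same degree as the gadgets, hence is an entire gadget. By its size, it is $\Delta_i$.

Thus $x_i'=h(\hat x_i)$ has exactly one neighbour in $\Delta_i$. Only the points of $C_i$ have this property. ∎

### 6.5. The contradiction

Let $\omega$ assign independent uniform values to all variables of all levels. In a part $\alpha$ of type $(p,A,\varepsilon)$, define the point $x_\alpha(\omega)$ by
$$\kappa_k(v,b)=\sigma_k(p,v,b),\qquad w_k(u,b)=\operatorname{enc}_{\sigma_k(u,p,b)}\bigl(i_{k,b},s_k(p)\bigr),$$
where $i_{k,b}$ is the $b$-th block of $\omega|_{D_k(p,A)}$. Conditional on all variables of higher levels, the level-$k$ record is uniform by (K1). Hence $x_\alpha(\omega)$ is a uniform point.

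The event $\mathcal G$ that all keys are good has positive probability. On $\mathcal G$, every transversal of these points is $k$-coherent for all $k$, with messages and signs given by $\omega$.

**Claim.** *Let $\alpha$ have sort $p$, and let $\beta,\beta'$ be distinct parts of the same type, of sort $q$, where $p\to q$. Almost surely on $\mathcal G$, the vertex $\hat x_\alpha(\omega)$ is not adjacent to both $\hat x_\beta(\omega)$ and $\hat x_{\beta'}(\omega)$.*

*Proof.* Let $E,E'$ be the two adjacency events, each intersected with $\mathcal G$. Suppose $\Pr(E\cap E')>0$.

Obtain $\omega^k$ from $\omega$ by flipping $s_l(q)$ and independently resampling all level-$l$ keys owned by $q$, for every $l\ge k$. Then $\omega^k$ has the same law as $\omega$ and agrees with it below level $k$. Since $B$ is Borel, $E'$ can be approximated in measure by events depending only on the $\zeta$'s and finitely many levels. Therefore
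$$\Pr\bigl[(\omega,\zeta)\in E,\ (\omega^k,\zeta)\in E'\bigr]\longrightarrow\Pr(E\cap E')>0.$$

Put $x=x_\alpha(\omega)$, $y=x_\beta(\omega)$ and $y'=x_{\beta'}(\omega^k)$. The point $x$ depends only on variables owned by $p$ or by its in-neighbours. Hence $x=x_\alpha(\omega^k)$.

The blocks encoded in $y$, and the keys encoding them, involve no variable owned by $q$. So $y,y'$ agree below level $k$. Conditioning on higher levels and using (K1), we see that from level $k$ onwards their records are independent and uniform, and independent of the common initial records.

Their joint law is therefore absolutely continuous with respect to product measure, so (7) holds for this pair almost surely. By (K3), $y\sim y'$ with probability tending to one.

For large $k$, it follows that with positive probability all of the following hold:

- $x,y,y'$ are faithful;
- $\hat x,\hat y,\hat y'$ form a triangle;
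- the processes $(x,y)$ and $(x,y')$ pass $k$ rounds, with equal messages and opposite signs in round $k$.

The last property depends only on the first $k$ records. Lemma 6.3 now gives a triangle in $L$ contradicting Lemma 6.1. ∎

Fix an outcome in $\mathcal G$ for which all $x_\alpha(\omega)$ are faithful and the Claim holds for all triples of parts. For each type, independently choose one of its $N$ parts uniformly at random.

By the Claim, two chosen points of different sorts have adjacent images in $B$ with probability at most $1/N$. By the choice of $N$, some choice has no such edges. Lemma 6.3, with $k=1$, turns it into a $1$-coherent transversal in $L$ with no edges between different sorts, in which every process stops. This contradicts Lemma 6.2 and proves Theorem 3. ∎
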